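\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\pr}{\mathrm{pr}}

\begin{document}
\title{Finsler metrics with positive flag curvature\\ on all complete complex flag manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that $G/T$ carries a Finsler metric of positive flag curvature whenever $G$ is a compact connected Lie group with simple factors of type $A$ and $T$ is a maximal torus. This covers the manifold of complete flags in $\mathbb{C}^n$ for every $n$, and the product of any number of two-spheres. Among all these spaces, only $S^2$ and $\mathrm{SU}(3)/T^2$ have a homogeneous metric of positive flag curvature. The construction keeps a Hamiltonian flow fixed and deforms the cotangent fibration by a Hilbert transform along its orbits.
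\end{abstract}

\section{Introduction}

Which closed manifolds carry a metric of positive curvature is an old and difficult question. For homogeneous Riemannian metrics the answer is known. In even dimensions, Wallach \cite{Wa} showed that the simply connected examples are the compact rank one symmetric spaces and three flag manifolds, of dimensions $6$, $12$ and $24$. Xu, Deng, Huang and Hu \cite{XDHH} proved that the list stays the same for homogeneous Finsler metrics of positive flag curvature; see \cite{XZ} for odd dimensions. In particular, the series $\mathrm{SU}(n)/T^{n-1}$ leaves the list after $n=3$.

Their obstruction is a flat flag which is forced by the invariance of the metric. This suggests the following question.

\begin{problem}\label{prob}
Which even dimensional compact simply connected coset spaces admit a Finsler metric of positive flag curvature, if the metric need not be invariant?
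\end{problem}

Xu and Deng \cite{XD} used Killing navigation to obtain a weaker property, namely one positively curved flag in each plane, on many coset spaces. In Riemannian geometry, Brendle and Hung \cite{BH} recently found positive sectional curvature on $S^2\times S^2$. Other products with two or three factors followed, among them $S^3\times S^3$ \cite{GFL}, $S^7\times S^7$ \cite{LP} and $S^2\times S^3\times S^2$ \cite{LX}. We know of no positively curved metric in the literature, Riemannian or Finsler, on $\mathrm{SU}(n)/T^{n-1}$ with $n\geq4$ or on a product of many two-spheres.

Our main theorem treats all of these spaces at once.

\begin{theorem}\label{main}
Let $G$ be a compact connected non-abelian Lie group whose simple factors are of type $A$, and let $T$ be a maximal torus. Then $G/T$ admits a smooth Finsler metric of positive flag curvature.
\end{theorem}

The second Betti number of $G/T$ is the semisimple rank of $G$. Comparing with the list in \cite{XDHH}, we obtain the following.

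\begin{corollary}
The following manifolds admit Finsler metrics of positive flag curvature, but no homogeneous ones:
\begin{enumerate}
\item the manifold of complete flags in $\mathbb{C}^n$, for every $n\geq4$;
\item the product of $r$ two-spheres, for every $r\geq2$;
\item more generally, every product of two or more complete complex flag manifolds.
\end{enumerate}
\end{corollary}

This is not a complete solution of Problem \ref{prob}. The proof does not cover the other Lie types or partial flag manifolds, and the metrics are not claimed to be reversible.

We start from a non-negatively curved Hamiltonian $h$ and replace it by $h\circ\Phi^{-1}$, where $\Phi$ is a homogeneous symplectic map. We generate $\Phi$ by the Hilbert transform, along the orbits, of a function that is linear in the momentum. The second variation of the curvature at a flat flag is then the integral of a square. It is positive as soon as a certain function along the orbit has a frequency in an explicit interval. This is a generic condition except along short closed geodesics. We control those by choosing $h$ close to minus the least eigenvalue of the momentum matrix.

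Several ingredients are known. Flag curvature as an invariant of a curve of Lagrangian subspaces is explained in \cite{AD,DV}, and our way of writing it is modelled on Loewner's matrices \cite{Lo}. Changing a Finsler metric by a homogeneous symplectic map is discussed in \cite{AB}. The use of positive frequencies was suggested by the link between adapted complex structures and non-negative curvature \cite{LS}. The background metric combines Katok's navigation \cite{Ka}, Cheeger deformations \cite{Ch} and Gelfand--Cetlin functions \cite{GS}. Minimizing a second variation over nearby flags is also central in \cite{BH}.

Section 2 contains preliminaries. Section 3 proves the second variation formula on symmetric spaces. Section 4 presents $G/T$ as a quotient of symmetric spaces and determines the short closed geodesics of the background metric. Section 5 chooses the deformation, and Section 6 proves Theorem \ref{main}.

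\section{Preliminaries in Finsler geometry}

\subsection{Hamiltonians and flag curvature}

A \emph{Hamiltonian} is a smooth real function on $T^*M\setminus0$, or on an open cone in it, which is positively homogeneous of degree one. We put $X_f=(\partial_pf,-\partial_xf)$ and $\{f,f'\}=X_ff'$, so that $[X_f,X_{f'}]=X_{\{f,f'\}}$. Let $\mathcal V$ be the vertical distribution and $\mathcal E$ the Euler field.

A positive Hamiltonian $h$ is the dual norm of a Finsler metric exactly when its fibre Hessian is positive definite on $\mathcal V/\R\mathcal E$. Its flow $\phi_t$ on $\{h=1\}$ is then the geodesic flow. In a parallel orthonormal frame normal to a geodesic, the linearized flow is $\dot\xi=\eta$, $\dot\eta=-R\xi$. The vertical space is $\{\xi=0\}$, and the symplectic form is
\begin{equation}\label{omega}
\omega((\xi,\eta),(\xi',\eta'))=\langle\xi,\eta'\rangle-\langle\eta,\xi'\rangle .
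\end{equation}
The flag curvature is positive if and only if $R$ is always positive definite; see \cite{Sh,DV}.

\subsection{The Loewner form}

Let $h$ be any Hamiltonian and $\Lambda$ a Lagrangian distribution containing $\mathcal E$. For a section $e(t)$ of $\Lambda$ along an orbit, put $\bar e(t)=d\phi_{-t}\,e(t)$. We define $Q(e)$ to be the coefficient of $st$ in the Taylor series of
$$\frac{\omega(\bar e(t),\bar e(s))}{s-t}.$$
Thus $Q(e)=\frac16\omega(\bar e,\bar e''')+\frac12\omega(\bar e',\bar e'')$ at $t=0$. Call a section \emph{trivial} if it has the form $f(t)\mathcal E+t^2e^*(t)$, with $e^*$ a section of $\Lambda$. Since $\Lambda$ is Lagrangian and $\mathcal E$ is invariant under the flow, adding a trivial section does not change $Q$.

\begin{lemma}\label{loewner}
Let $h>0$ on $T^*M\setminus0$, let $\Phi$ be a homogeneous symplectomorphism, and put $\Lambda=\Phi^*\mathcal V$. If $Q(e)>0$ for all non-trivial sections of $\Lambda$, then $h\circ\Phi^{-1}$ is the dual norm of a Finsler metric of positive flag curvature.
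\end{lemma}

\begin{proof}
We may assume that $\Phi$ is the identity. For $e=te^*$, the number $Q(e)$ is the fibre Hessian of $h$ evaluated on $e^*(0)$. Hence $h$ is dual to a Finsler metric. Now take $e=(0,z(t))$ in a parallel frame. The derivatives of $\bar e$ are found by iterating $(\xi,\eta)\mapsto(\dot\xi-\eta,\dot\eta+R\xi)$. They are
$$(-z,\dot z),\qquad(-2\dot z,\ddot z-Rz),\qquad(-3\ddot z+Rz,*).$$
Therefore $Q(e)=|\dot z|^2+\frac13\langle Rz,z\rangle$, and $R$ is positive definite.
\end{proof}

\subsection{Exponential polynomials}

The \emph{spectrum} of a function of $t$ of polynomial growth is the support of its Fourier transform. An \emph{exponential polynomial} is a finite linear combination of terms $t^me^{i\nu t}$. Its spectrum is the set of frequencies $\nu$ that occur. The Hilbert transform $\sH$ multiplies each term by $i\,\mathrm{sgn}\,\nu$. For a function $b(t)$, we write $b_m$ for the coefficient of $t^m$ in its Taylor series.

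\begin{lemma}\label{square}
Let $a>0$. Let $b$ be a real exponential polynomial with $m\le1$ in every term and with spectrum in $[-a,a]$. Then for all real $r_0,r_1$,
$$(\sH(b^2))_3+a(b_1^2+r_1^2)+\tfrac{a^3}3(b_0^2+r_0^2)+(a^2b_0-2b_2)r_1-(a^2b_1+2b_3)r_0\geq0 .$$
Equality forces the spectrum of $b$ to lie in $\{\pm a\}$.
\end{lemma}

\begin{proof}
Let $\Theta=u-i\tilde u$, with $u,\tilde u$ real, be the solution of $(\partial_t-ia)^2\Theta=0$ with $\Theta_0=b_0-ir_0$ and $\Theta_1=b_1-ir_1$. Then
$$u_2=ar_1+\tfrac{a^2}2b_0,\quad\tilde u_2=-ab_1+\tfrac{a^2}2r_0,\quad u_3=-\tfrac{a^2}2b_1+\tfrac{a^3}3r_0,\quad\tilde u_3=-\tfrac{a^2}2r_1-\tfrac{a^3}3b_0 .$$
The products $b\Theta$ and $u\Theta$ have non-negative spectrum. Hence $\sH(bu)-b\tilde u$ and $\sH(u^2)-u\tilde u$ are polynomials of degree at most two (this is Bedrosian's identity \cite{Be}). For $F=(b-u)^2$ we get
$$(\sH F)_3=(\sH(b^2))_3-((2b-u)\tilde u)_3 .$$
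Substituting the coefficients above shows that this is the left side of the inequality.

Let $F^+$ be the part of $F$ with positive frequencies. Since $F$ vanishes to order four at $0$, we have $(\sH F)_3=2iF^+_3$. Moving the contour below the origin, the residue theorem gives $\int_\R Ft^{-4}dt=2\pi iF_3^+$. Thus
$$(\sH F)_3=\frac1\pi\int_\R\frac{(b-u)^2}{t^4}\,dt ,$$
which proves both assertions.
\end{proof}

\section{A second variation formula on symmetric spaces}

\subsection{Invariant Hamiltonians with a drift}

Let $N$ be a compact Riemannian symmetric space and $I(N)$ the identity component of its isometry group. We identify covectors with vectors, and vectors with infinitesimal transvections. Let $\mathcal U\subset T^*N\setminus0$ be an $I(N)$-invariant open cone. Let $h^0$ be an invariant Hamiltonian on $\mathcal U$ whose fibre Hessian $P$ is positive semidefinite. For a Killing field $W$ we put
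$$h=h^0+\langle W,p\rangle .$$

At $\zeta=(x,p)$, let $v$ be the fibre gradient of $h^0$. By invariance, $v$ lies in every maximal abelian subspace containing $p$, and $P[u,p]=[u,v]$ for $u$ in the isotropy algebra. Define non-negative operators on $T_xN$ by
$$a=(-\ad_v^2)^{1/2},\qquad c=(-\ad_p^2)^{1/2},\qquad S=ac .$$
The restricted root decomposition shows that $a,c,P$ commute, that $Pc=a$, and that $P\geq a/\|c\|$.

The orbit of $\zeta$ is $\phi_t\zeta=\tau_t\zeta$, where $\tau_t=e^{tW}e^{tv}\in I(N)$. We trivialize all bundles along it by $\tau_t$. In the Levi-Civita splitting, $\omega$ is given by (\ref{omega}), and the linearized flow is $e^{t\mathsf A}$ with
$$\mathsf A(\xi,\eta)=(P\eta,-S\xi).$$

\begin{lemma}\label{formula}
Let $e(t)=(y(t),z_0+tz_1)$ be a section of a Lagrangian distribution along this orbit. Then $Q(e)=Q_0(z)+Q_1(y,z)+Q_2(y)$, where
\begin{align*}
Q_0(z)&=\langle Pz_1,z_1\rangle+\tfrac13\langle Pa^2z_0,z_0\rangle,\\
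Q_1(y,z)&=\langle a^2y_0-y_2,z_1\rangle-\langle a^2y_1+y_3,z_0\rangle,\\
Q_2(y)&=\langle Sy_1,y_1\rangle+\tfrac13\langle Sa^2y_0,y_0\rangle .
\end{align*}
\end{lemma}

\begin{proof}
Put $\mathrm{C}=\cos((s-t)a)$ and $\mathrm{S}=\sin((s-t)a)/a$, read as power series. Since $PS=a^2$,
$$\omega(\bar e(t),\bar e(s))=\langle P\mathrm{S}z(t),z(s)\rangle+\langle S\mathrm{S}y(t),y(s)\rangle+\langle\mathrm{C}y(t),z(s)\rangle-\langle\mathrm{C}z(t),y(s)\rangle .$$
Divide by $s-t$ and read off the coefficient of $st$.
\end{proof}

\subsection{Vector fields which detect a flat direction}

Let $V$ be a vector field on $N$. Let $D(t)$ be the transpose of $\nabla V$ along the orbit. For $z\in\ker a$ define
\begin{equation}\label{gamma}
\gamma_z(t)=(D(t)z)^\perp-\ad_z\ad_p^{-1}(D(t)p)^\perp .
\end{equation}
Here $\perp$ denotes the component orthogonal to $\ker a$. The formula makes sense because $\ad_p$ is invertible on the image of $\ad_v$. Note that $\gamma_p=0$.

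We say that $V$ \emph{detects} $z$ if $a$ has an eigenvector $e$, with eigenvalue $s>0$, such that the spectrum of $\langle\gamma_z,e\rangle$ meets $(-s,s)$. The undetected vectors form a linear subspace.

\begin{lemma}\label{open}
Detection is an open condition on $(\zeta,v,z)$, with $z\in\ker a$, and on $V$ in the $C^1$ topology.
\end{lemma}

\begin{proof}
Choose a Schwartz function $\varphi$, with spectrum compactly contained in $(-s,s)$, such that $\int\varphi\,\Pi\gamma_z\,dt\neq0$. Here $\Pi$ is the spectral projection of $a$ for the eigenvalues near $s$. It commutes with $\ad_z\ad_p^{-1}$. So $\Pi\gamma_z(t)$ is bounded and depends continuously on the data for each $t$. By dominated convergence the integral stays nonzero.
\end{proof}

Call a function or tensor field \emph{finite} if its $I(N)$-translates span a finite dimensional space. Along an orbit, a finite tensor field is a trigonometric polynomial.

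Now let $V$ be finite and put $\theta=\langle V,p\rangle$. Suppose that $\chi_1,\chi_2$ are finite Hamiltonians on $\mathcal U$ such that
\begin{equation}\label{positive}
f_1=\chi_1+i\theta\quad\mbox{and}\quad f_2=\chi_2+\tfrac i2\{\chi_1,\theta\}
\end{equation}
have non-negative spectrum along every orbit. Let $\Phi_\epsilon$ be the time one map of $\epsilon\chi_1+\epsilon^2\chi_2$. On compact subsets of $\mathcal U$,
$$\Phi_\epsilon^*\mathcal V=\{(B\eta,\eta)\},\qquad B=\epsilon B'+\epsilon^2B''+O(\epsilon^3),$$
where $B$ is symmetric and $B',B''$ are finite tensor fields.

Fix an orthonormal basis $e^j$ of common eigenvectors of $a$ and $c$, with eigenvalues $a_j$ and $c_j$.

\begin{lemma}\label{spectra}
\begin{enumerate}
\item The spectrum of $\langle B'e^j,e^l\rangle$ lies in $[-a_j-a_l,a_j+a_l]$.
\item For $z\in\ker a$ and $a_j>0$, the function $\langle cB'z+\gamma_z,e^j\rangle$ has no frequency in $(-a_j,a_j)$.
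\item For $z\in\ker a$, the function $\langle B''z,z\rangle+\sH\langle cB'z,B'z\rangle$ is constant.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $z$ be an eigenvector of $a$ at $\zeta$, with eigenvalue $s\geq0$. Extend it to a smooth local section $z(w)$ of the spectral subbundle of $a^2$ for the eigenvalues near $s^2$. Transporting $z(w)$ by the isometry $\tau_t$ of the orbit of $w$ defines a vertical vector field $Y_t$ near $\phi_t\zeta$. It satisfies
$$\phi_t^*Y_t(w)=e^{-t\mathsf A(w)}(0,z(w)).$$

Write $L_f$ for the Lie derivative along $X_f$. The operator $L_\theta$ preserves vertical fields. Modulo $\epsilon^3$, the Campbell--Hausdorff formula gives
$$\exp(L_{\epsilon\chi_1+\epsilon^2\chi_2})\exp(i\epsilon L_\theta)Y_t=\exp(L_{\epsilon f_1+\epsilon^2f_2})Y_t ,$$
and the left side is a complex section of $\Phi_\epsilon^*\mathcal V$. Its value at $\phi_t\zeta$ therefore has the form
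$$e(t)=(0,z)+\epsilon\,(B'z,\eta)+\epsilon^2(B''z+B'\eta,\,*).$$

The coefficients of $e^{-t\mathsf A}e(t)$ are sums of products of $w$-derivatives, at $w=\zeta$, of the functions $f_1\circ\phi_t$ and $f_2\circ\phi_t$ and of one factor $\phi_t^*Y_t$. These derivatives are exponential polynomials in $t$, since they arise from matrix exponentials. The derivatives of $f_1\circ\phi_t$ and $f_2\circ\phi_t$ have spectrum in $[0,\infty)$, and those of $\phi_t^*Y_t$ have spectrum in $[-s,\infty)$. To see this, integrate against a Schwartz function that annihilates all the frequencies occurring for $w$ near $\zeta$, and differentiate under the integral. Hence $e^{-t\mathsf A}e(t)$ has spectrum in $[-s,\infty)$.

The explicit form of $e^{t\mathsf A}$ now shows that the first component of $e(t)$, paired with $e^l$, has spectrum in $[-s-a_l,\infty)$. Since $B'$ is real, this proves (1).

Let $s=0$, and put $b^j=\langle B'z,e^j\rangle$ and $\eta^j=\langle\eta,e^j\rangle$. The functional $(\xi,\eta)\mapsto\langle c\xi-i\eta,e^j\rangle$ is an eigenvector of $\mathsf A$ with eigenvalue $ia_j$. Therefore
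\begin{equation}\label{edge}
c_jb^j-i\eta^j\ \mbox{ has spectrum in }[a_j,\infty).
\end{equation}
The imaginary part of $\eta$ is $L_\theta Y_t$. So (2) follows by taking the real part in (\ref{edge}), once we show that $(L_\theta Y_t)^\perp=\gamma_z$.

We have $L_\theta Y_t=Dz+\nabla_{X_\theta}Y_t$ and $X_\theta=(V,-Dp)$. The field $Y_t$ takes values in the spectral subbundle that extends $\ker a$. This subbundle is parallel in horizontal directions. It is constant in the vertical directions in $\ker a$, because $\ker a$ is a Lie triple system which contains $v(p')$ for all nearby $p'\in\ker a$. It is equivariant under the isotropy group, so in the vertical direction $[u,p]$, with $u$ in the image of $\ad_v$, the normal derivative of $Y_t$ is $[u,z]$. This gives (\ref{gamma}).

Finally, the $\epsilon^2$ term shows that $\langle B''z,z\rangle+\sum_jb^j\eta^j$ has non-negative spectrum. By (1) and (\ref{edge}), so does each $b^j(\eta^j+ic_jb^j)$. Hence so does $\langle B''z,z\rangle-i\sum_jc_j(b^j)^2$. This is equivalent to (3).
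\end{proof}

\subsection{The second variation}

\begin{theorem}\label{second}
Keep the assumptions above. Let $0<\epsilon_k\to0$ and $\zeta_k\to\zeta\in\mathcal U$. Suppose that the sections $(Bz^k,z^k)$ of $\Phi_{\epsilon_k}^*\mathcal V$ along the orbits of $\zeta_k$ have $Q\leq0$, where $z^k=z^k_0+tz^k_1$ converges to $z=z_0+tz_1$. Then $z_0$ and $z_1$ lie in $\ker a$, and $V$ detects neither of them.
\end{theorem}

\begin{proof}
Pass to a subsequence along which the eigenbases converge, and write $\epsilon$ for $\epsilon_k$. Call an index $j$ \emph{slow} if $a_j\to0$ and \emph{fast} otherwise. Split $z^k=z^s+z^f$ accordingly. Then $Q_0(z^k)=Q_0(z^s)+Q_0(z^f)$. Since $P\geq a/\|c\|$, there is $C>0$, independent of $k$, with
$$CQ_0(z^f)\geq|z^f|^2,\qquad CQ_0(z^s)\geq\sum_{j\ \mathrm{slow}}a_jm_j^2 ,$$
where $m_j=|\langle z^k_1,e^j\rangle|+a_j|\langle z^k_0,e^j\rangle|$.

Consider two slow indices with $a_l\leq a_j$. By Lemma \ref{spectra}(1) and Bernstein's inequality, the $m$-th derivative of $\langle B'e^j,e^l\rangle$ is $O(a_j^m)$. Inserting this in the formula for $Q_1$ shows that this pair contributes $O(a_jm_j)$ to $Q_1(B'z^s,z^s)$. Completing the square gives
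\begin{equation}\label{slow}
Q_0(z^s)+\epsilon\,Q_1(B'z^s,z^s)\geq-o(\epsilon^2).
\end{equation}
The other terms of first order are $O(\epsilon|z^f|)$. So $Q\leq0$ implies $|z^f|=O(\epsilon)$. In particular $z_0,z_1\in\ker a$, and we may assume that $z^f/\epsilon$ converges to some $w=w_0+tw_1$.

Divide the formula of Lemma \ref{formula} by $\epsilon^2$ and use (\ref{slow}). In the limit,
\begin{equation}\label{limit}
Q_0(w)+Q_1(B'z,w)+Q_1(B'w,z)+Q_1(B''z,z)+Q_2(B'z)\leq0 .
\end{equation}
Put $b^j=\langle B'z,e^j\rangle$. Since $z$ takes values in $\ker a$, we have $Q_1(y,z)=-\langle y,z\rangle_3$ for every $y$. By polarizing Lemma \ref{spectra}(3),
$$Q_1(B''z,z)=\sum_jc_j\,(\sH((b^j)^2))_3 .$$
For slow $j$, the function $b^j$ is a polynomial and contributes nothing. For fast $j$, write $\langle w,e^j\rangle=c_j(r_0+tr_1)$. The terms of (\ref{limit}) with index $j$ then add up to $c_j$ times the expression in Lemma \ref{square}, with $a=a_j$ and $b=b^j$.

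Hence each of these expressions vanishes, and $b^j$ has spectrum in $\{\pm a_j\}$. The same then holds for $\langle B'z_0,e^j\rangle$ and $\langle B'z_1,e^j\rangle$. Lemma \ref{spectra}(2) finishes the proof.
\end{proof}

\section{Submersions onto flag manifolds}

The case of $S^2$ is trivial. So we may take
$$G=\mathrm U(n_1)\times\cdots\times\mathrm U(n_r)\subset\mathrm U(n),\qquad n_i\geq2,\quad n\geq3,$$
with $T$ the diagonal torus. Put $M=G/T$ and $d=\dim M$. We regard $\mathfrak g$ as a space of Hermitian matrices, and let $\mathfrak m$ consist of those with zero diagonal. A covector of $M$ is a class $[g,p]$ with $p\in\mathfrak m$. Its moment is $\mu=gpg^{-1}$.

\subsection{The symmetric spaces $N_\cP$}

A \emph{partition} $\cP$ will mean a partition of $\{1,\dots,n\}$ which refines the one given by the factors of $G$, and in which some block has at least two elements. A \emph{segment} of $\cP$ is a set $A$ consisting of the $m$ smallest elements of a block, for some $m\geq2$.

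Put $N_A=\mathrm U(A)$ if $|A|\geq3$. If $|A|=2$, let $N_A=S^2$ be the quotient of $\mathrm U(A)$ by its diagonal torus. Define
$$N_\cP=G\times\prod_AN_A ,$$
the product being over the segments of $\cP$. Multiplying the components, with the segments in order of decreasing size, defines a submersion $\pr:N_\cP\to M$.

This map is the quotient by a free isometric action of a group $K_\cP$, which is a product of the groups $\mathrm U(A)$ and of circles. The group $\mathrm U(A)$ acts on $N_A$ from the left, and from the right on the factor of the next larger segment, or on $G$ if $A$ is a block. The last index of each segment with $|A|\geq3$ gives a circle acting on $N_A$ from the right. Each one-element block gives a circle acting on $G$ from the right.

Covectors that annihilate the orbits of $K_\cP$ are called \emph{horizontal}. The horizontal lift of $[g,p]$ at $(g,1,\dots,1)$ is $(p,(p_A)_A)$, where $p_A$ is the principal submatrix of $p$ indexed by $A$.

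Let $y_A(p)$ be the largest eigenvalue of $p_A$. Fix positive numbers $\beta_A$ which are linearly independent over $\mathbb Q$, and put $y_\cP=\sum_A\beta_Ay_A$. Let $p_\cP\in\mathfrak m$ have entry $1$ at $(j,l)$ if $j\neq l$ lie in the same block, and $0$ elsewhere.

Choose pairwise disjoint $T$-invariant open cones $\mathcal O_\cP\subset\mathfrak m$ around the matrices $p_\cP$. We take them so small that the following holds for all $p\in\mathcal O_\cP$ and all segments $A$.
\begin{itemize}
\item The eigenvalue $y_A$ is simple. We denote a unit eigenvector by $u_A$ and the projection onto it by $\Pi_A$.
\item All entries of $u_A$, and all off-diagonal entries of $p_A$, are nonzero.
\item If $|A|\geq3$, the last entry of $u_A$ has modulus less than $1/\sqrt2$.
\item If $l\notin A$ lies in the block of $A$, the column $(p_{jl})_{j\in A}$ is not orthogonal to $u_A$.
\end{itemize}

\begin{lemma}\label{nullity}
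Let $p\in\mathcal O_\cP$ and $Z\in\mathfrak m$. If $[Z_A,\Pi_A]=0$ for all segments $A$, then $Z_J\in\R p_J$ for every block $J$.
\end{lemma}

\begin{proof}
On the two-element segment of $J$, the matrix $Z_A$ commutes with $p_A$ and has zero diagonal, so it is a real multiple of $p_A$. Subtract that multiple of $p$ and proceed by induction on $|A|$. Suppose that $Z_A$ vanishes except for its last column $\varsigma$ and its last row. Write $u_A=(u',u'')$, with $u''$ the last entry. The equation $Z_Au_A=su_A$ reads $\varsigma u''=su'$ and $\varsigma^*u'=su''$. Hence $s|u'|^2=s|u''|^2$. So $s=0$ and $\varsigma=0$.
\end{proof}

\subsection{The background metric}

Let $\lambda(p)$ be the vector of eigenvalues of $p$. We identify conjugation invariant functions of $p$ with symmetric functions of $\lambda$. This identification preserves smoothness \cite{Sc} and convexity \cite{Da}. Both statements allow an extra variable on which the group acts trivially.

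\begin{lemma}\label{caps}
There are $\delta>0$ and smooth symmetric functions $f_\cP(\lambda)$, homogeneous of degree one, such that $y_\cP-f_\cP>\delta|p|$ at $p_\cP$, and $y_\cP-f_\cP<-2\delta|p|$ on $\mathfrak m\setminus\mathcal O_\cP$, apart from the origin.
\end{lemma}

\begin{proof}
Let $p\in\mathfrak m$ have the same eigenvalues as $p_\cP$. Then $\rho=p+I$ is positive semidefinite with unit diagonal. So $y_A(p)\leq|A|-1$, with equality only if $\rho_A$ has rank one. If equality holds for all segments, the diagonal blocks of $\rho$ already account for $\tr\rho^2=\sum_J|J|^2$. Then $p$ is $T$-conjugate to $p_\cP$.

Thus $y_\cP$, restricted to the matrices in $\mathfrak m$ with these eigenvalues, attains its maximum only on the $T$-orbit of $p_\cP$. On the unit sphere, take $f_\cP$ equal to this maximum minus $2\delta$ at the eigenvalues of $p_\cP$. Take it no smaller anywhere, and large outside a small neighbourhood of those eigenvalues. For small $\delta$ this has the required properties.
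\end{proof}

The \emph{cap} of $\cP$ is the set $\{y_\cP-f_\cP\geq-\delta|p|\}$, and its \emph{core} is $\{y_\cP-f_\cP>\delta|p|\}$. We say that $\cP$ is \emph{available} at $[g,p]$ if $p$ lies in the cap of no other partition. At every covector some partition is available, and this is an open condition.

Let $\sigma$ be a smooth convex function which vanishes exactly on $(-\infty,-\delta]$ and satisfies $\sigma(s)=s$ for $s\geq\delta$. Let $h_*(p)$ be minus the least eigenvalue of $p$. Let $h_0$ be an invariant Minkowski norm on the traceless Hermitian matrices with $\frac12h_*\leq h_0\leq2h_*$. For $\kappa>0$ put
$$H_\cP(\lambda,y)=h_0(\lambda)+\kappa\,|\lambda|\,\sigma\Big(\frac{y-f_\cP(\lambda)}{|\lambda|}\Big).$$
The Hessian of the second summand is a non-negative term of rank one, plus $O(\kappa)$ times the Hessians of $f_\cP$ and $|\lambda|$. We always take $\kappa$ so small that $H_\cP-\frac12h_0$ is convex. The function $H_\cP$ is non-decreasing in $y$.

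Given a real diagonal matrix $W$, we define a Hamiltonian on $T^*M$ by
\begin{equation}\label{background}
h[g,p]=H_\cP(\lambda(p),y_\cP(p))+\tr(W\mu),
\end{equation}
where $\cP$ is any available partition. For small $W$ and $\kappa$, this is the dual norm of a Finsler metric.

The right side of (\ref{background}) lifts to a Hamiltonian on $T^*N_\cP$ of the kind studied in Section 3. We evaluate $\lambda$ on the traceless part of the first component of the momentum, and $y_A$ on the component in $N_A$. The drift $W$ acts on the first factor from the left. The lift is smooth on an invariant open cone which contains all nonzero horizontal covectors.

Let $v$ be the gradient of $H_\cP$ with respect to the first component of the momentum, and let $b=\partial_yH_\cP$. The matrices $v$ and $p$ have the same eigenspaces. The orbit of $[g,p]$ is
\begin{equation}\label{orbit}
\big[\,e^{itW}ge^{itv}R_t,\ R_t^{-1}pR_t\,\big],\qquad R_t=\prod_Ae^{itb\beta_A\Pi_A},
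\end{equation}
with the segments in order of decreasing size. The flow preserves each cap.

We now fix the constants. For small $\kappa$ we have $\tr(pv)\geq\frac14h_*(p)$, and $p$ is traceless on each factor of $G$. So there is $s_0>0$, depending only on $n$, such that $\ad_v$ has an eigenvalue $s\geq s_0$ on $\mathfrak g\otimes\mathbb C$. Put
$$\ell_0=4\pi(3d+1)/s_0 .$$
Choose $W$ so that $|\tr(Wp)|\leq\frac14h_*(p)$ for all traceless $p$, and so that the differences $W_j-W_l$, $j\neq l$, are pairwise distinct and smaller than $\pi/(2\ell_0)$ in modulus. A closed orbit in $\{h=1\}$ is called \emph{short} if its period is at most $\ell_0$.

\subsection{Short closed geodesics}

\begin{proposition}\label{closed}
Let $h_0$ be sufficiently close to $h_*$, and then let $\kappa$ be sufficiently small. The covectors on short closed orbits form finitely many $T$-orbits. Each of these contains a covector $\zeta=[g,p]$ with the following properties.
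\begin{enumerate}
\item The matrices $g$ and $p$ are real. For some partition $\cP$, the matrix $p$ is block diagonal and lies in the core of $\cP$.
\item The moment $\mu$ is diagonal. The matrix $g$ maps the coordinate subspace of each block onto a coordinate subspace on which $\mu$ has distinct entries. The stabilizer of $gT$ in $T$ consists of the matrices that are scalar on these subspaces.
\item We have $\phi_t\zeta=e^{it\xi}\zeta$, where $\xi=W+gvg^{-1}+\kappa Y$ and $Y$ belongs to a fixed finite set of diagonal matrices.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $[g,p]$ have period $\ell\leq\ell_0$. By (\ref{orbit}), $\mu$ commutes with $e^{i\ell W}$, so $\mu$ is diagonal. Hence $p$, $v$ and $g^{-1}Wg$ commute with each other and with
$$\Gamma=\exp i\ell(g^{-1}Wg+v).$$
Periodicity also gives $\Gamma R_\ell\in T$.

\emph{Step 1: location.} Take a sequence of such orbits with $h_0\to h_*$ and $\kappa\to0$, and pass to a subsequence along which all the data converge. The periods are bounded below, because the curves have speed bounded below and bounded acceleration.

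In the limit $\Gamma$ is diagonal. Within each factor of $G$, group the indices into blocks according to its eigenvalues. Then $p$, $v$ and $g^{-1}Wg$ are block diagonal in the limit. On each block $v$ has simple spectrum, since otherwise some $\ell(W_j-W_l)$ would lie in $2\pi\mathbb Z$.

The limit $v$ is a subgradient of $h_*$ at $p$. This implies that $\rho=p/h_*(p)+I\geq0$ has its range in the eigenspace of $v$ for the eigenvalue $1/n$. So each block of $\rho$ has rank one and unit diagonal. Thus the blocks form a partition $\cP$, and the limit $p$ is $T$-conjugate to a positive multiple of $p_\cP$.

Far out in the sequence, $p$ therefore lies in the core of $\cP$, and $b=\kappa$. There $R_\ell$ is block diagonal, hence so is $\Gamma$. The spectra of $\Gamma$ on different blocks of one factor are disjoint. So $p$, $v$ and $g^{-1}Wg$ are exactly block diagonal, and $v$ and $p$ have simple spectrum on each block. This gives (2); for the stabilizer, use that the off-diagonal entries of each block of $p$ are nonzero.

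\emph{Step 2: the shape of $p$.} The maps $p\mapsto e^{-is\Pi_A}pe^{is\Pi_A}$ define commuting circle actions near the cap, and these commute with $T$. The resulting torus action has finitely many stabilizers on the cap, which is compact modulo scaling. Since $\Gamma R_\ell\in T$, the element $(\ell\kappa\beta_A)_A$ lies in the projection of the stabilizer of $p$ to the product of these circles. For small $\kappa$ it lies in the Lie algebra of that projection. As the $\beta_A$ are rationally independent, the projection is onto.

So for each segment $A$ there is a real diagonal matrix $\Delta$ with $[\Pi_A+\Delta,p]=0$. Restricting to $A$ gives $[\Delta_A,p_A]=0$, so $\Delta_A$ is scalar. Then each column $(p_{jl})_{j\in A}$, with $l\notin A$ in the same block, is an eigenvector of $\Pi_A$. It is not orthogonal to $u_A$, so it is a multiple of $u_A$.

By induction on $|A|$, we can conjugate by $T$ so that all these columns, and all $u_A$, have positive entries. If $A'$ is the segment after $A$, the new column has squared length $y_{A'}(y_{A'}-y_A)$. Hence $p$ is real and is determined by the numbers $y_A$. Multiplying $g$ on the left by an element of $T$, we make it real as well. This gives (1).

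The projection $E_A=I_A-\Pi_A$ commutes with $p$. So $gE_Ag^{-1}$ is diagonal with entries $0$ and $1$, and $y_A=-\tr(E_Ap)$. Substituting $\Pi_A=I_A-E_A$ in (\ref{orbit}) gives (3), with $Y=-\sum_A\beta_A\,gE_Ag^{-1}$.

\emph{Step 3: finiteness.} There are finitely many choices for $\cP$, for the coordinate subspaces in (2), and for the matrices $gE_Ag^{-1}$. Fix them, and let $\mathfrak t_x$ be the Lie algebra of the stabilizer in (2). The class of $\ell\xi$ modulo $\mathfrak t_x$ is a bounded lattice vector, so there are finitely many possibilities for it.

On $\mathfrak t_x^\perp$, which contains $\mu$, the function
$$h_0-\kappa f_\cP+\tr((W+\kappa Y)\,\cdot\,)$$
is a Minkowski norm. It has value $1$ and differential $\xi$ at $\mu$. So the direction of $\xi$ modulo $\mathfrak t_x$ determines $\mu$. In turn $\mu$ determines the $y_A$, then $p$, and then $g$ up to $T$.
\end{proof}

From now on $h_0$ and $\kappa$ are fixed as in this proposition, with $\kappa$ also so small that $\kappa|Y|$ is less than a quarter of every $|W_j-W_l|$, $j\ne l$.

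\section{The choice of the vector field}

A smooth map $U:M\to\mathfrak g$ defines a $K_\cP$-invariant vector field $V_U$ on each $N_\cP$. Its value at a point $q$ is that of the left translation of the first factor generated by $iU(\pr\,q)$. The function $\theta=\langle V_U,p\rangle$ descends to $\tr(U\mu)$ on $T^*M$, whatever $\cP$ is.

A \emph{null pair} consists of a covector $\zeta=[g,p]$ with $h=1$ and a unit matrix $Z\in\mathfrak m$, orthogonal to $p$, whose horizontal lift $z=(Z,(Z_A)_A)$ lies in $\ker a$. The last condition means that $[Z,p]=0$, and that $[Z_A,\Pi_A]=0$ for all segments if $b>0$. The null pairs form a compact subset of a manifold of dimension less than $3d$. We say that $U$ \emph{detects} the pair if $V_U$ detects $z$ for some available partition.

Let $x(t)$ be the geodesic of $\zeta$. For a matrix $X$ put
$$X_t=e^{itW}gXg^{-1}e^{-itW},$$
and let $X_t^*$ be the value at $x(t)$ of the Killing field generated by $iX_t$, extended complex linearly. At any time when $U(x(t))=0$,
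\begin{equation}\label{D}
\langle D(t)z,e\rangle=\tr\big(dU(\pr_*\tau_te)\,Z_t\big),
\end{equation}
and the same holds with $p$ in place of $z$ and $Z$. Let $E\in\mathfrak g\otimes\mathbb C$ satisfy $[v,E]=sE$ with $s>0$, and regard $E$ as a complex tangent vector to the first factor. Then $E$ is an eigenvector of $a$ with eigenvalue $s/2$, and
\begin{equation}\label{E}
\pr_*\tau_tE=e^{ist/2}E_t^* .
\end{equation}

\begin{lemma}\label{long}
Suppose that $\zeta$ does not lie on a short closed orbit. Then every null pair $(\zeta,Z)$ has a compact neighbourhood such that the maps $U$ which detect all null pairs in it are dense.
\end{lemma}

\begin{proof}
Diagonalize $p$ and $Z$ simultaneously, and let $E$ be a root vector with $[v,E]=sE$ and $s\geq s_0$. The operator $\ad_z\ad_p^{-1}$ acts on its root plane as a real scalar $r$. Put $Z'=Z-rp\neq0$. By (\ref{D}) and (\ref{E}), at times when $U(x(t))=0$,
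$$\langle\gamma_z(t),E\rangle=e^{ist/2}\,\tr\big(dU(E_t^*)Z'_t\big).$$
For Schwartz functions $\varphi$ with spectrum in $(-s/4,s/4)$, consider the functionals
$$U\mapsto\int\varphi\,\langle\gamma_z,E\rangle\,dt .$$
We claim that they span a space of dimension at least $3d$.

Suppose that the functional of $\varphi$ vanishes. Take a short interval $I$, and a $\mathfrak g$-valued one-form $\vartheta$, compactly supported along the arc $x(I)$, which annihilates $\dot x$. There are maps $U_k$, supported within distance $1/k$ of the arc, which vanish on the arc, satisfy $dU_k=\vartheta$ there, and have bounded differentials. Dominated convergence gives
$$\int_{x(t)\in x(I)}\varphi(t)\,e^{ist/2}\,\tr\big(\vartheta(E_t^*)Z_t'\big)\,dt=0 .$$

The curve $x$ is a real analytic immersion. If it meets $x(I)$ at uncountably many times outside $I$, then, when parametrized by Riemannian arc length, it is invariant under a translation or a reflection of the parameter. A reflection would force its velocity to vanish somewhere. A translation makes the orbit closed. So up to a countable set, the domain of integration is $I$ if the orbit is not closed, and $I+\ell\mathbb Z$ if it has period $\ell$.

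The eigenspace of $\ad_v$ for the eigenvalue $s$ consists of nilpotent matrices, whereas the complexified isotropy algebras consist of semisimple ones. So $X\mapsto X^*_t$ is injective on this eigenspace. Its image is annihilated by the covector $\phi_t\zeta$, while $\dot x$ is not. As $I$ and $\vartheta$ are arbitrary, we get $\varphi=0$ if the orbit is not closed. If it is closed, $e^{i\ell W}$ commutes with $\mu$, and we get
$$\sum_{m\in\mathbb Z}\varphi(t+m\ell)\,e^{ism\ell/2}\,\mathrm{Ad}(e^{im\ell W})(E_0\otimes Z_0')=0\quad\mbox{for all }t .$$
Project to an eigenspace of $\mathrm{Ad}(e^{i\ell W})$ in which $E_0\otimes Z'_0$ has a nonzero component. It follows that the Fourier transform of $\varphi$ vanishes on a fixed coset of $2\pi\mathbb Z/\ell$. Since $\ell>\ell_0$, this coset has at least $3d$ points in $(-s/4,s/4)$. The claim follows.

Choose $3d$ independent real functionals among the real and imaginary parts. Using the spectral projection of Lemma \ref{open}, extend them smoothly to all nearby pairs $(\zeta,Z)$, null or not. A nearby null pair is detected if one of them is nonzero. Choose maps $U_1,\dots,U_{3d}$ on which the functionals are independent, throughout a compact neighbourhood.

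Given $U$, consider the coefficients $\alpha\in\R^{3d}$ for which all the functionals vanish on $U+\sum\alpha_mU_m$ at some pair in the neighbourhood. They form the image of a smooth map from a manifold of dimension less than $3d$. This image has measure zero.
\end{proof}

\begin{lemma}\label{short}
Some $U$ detects all null pairs on short closed orbits.
\end{lemma}

\begin{proof}
By Proposition \ref{closed}, these orbits project to finitely many $T$-orbits in $M$. We use maps $U$ which are constant on all $T$-orbits and vanish on these particular ones.

Let $\zeta=[g,p]$ be as in Proposition \ref{closed}, with period $\ell$. The tangent space of the $T$-orbit of $gT$ is represented by real matrices in $\mathfrak m$. Purely imaginary block diagonal matrices in $\mathfrak m$ are orthogonal to it and are fixed by the stabilizer. By the slice theorem, we can therefore prescribe $dU$ arbitrarily on such matrices.

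\emph{The null directions.} Let $\mathcal N$ be the space of all $Z\in\mathfrak m$ whose lift lies in $\ker a$. By Lemma \ref{nullity}, it is the direct sum of
$$\mathcal N_0=\Big\{\sum_Js_Jp_J\Big\}$$
and of the planes $\mathcal N_{jl}$ which $g$ conjugates to the root planes $\{j,l\}$ of $G$ with $\mu_j=\mu_l$. The latter join different blocks.

Compose $\tau_\ell$ with the element of $K_\cP$ that brings the lifted covector back to itself, and call the result $\tau$. It acts on $\mathcal N$ by conjugating $gZg^{-1}$ with $e^{i\ell W}$. Since $V_U$ is $K_\cP$-invariant, $\gamma_z(t+\ell)=\tau^{-1}\gamma_{\tau z}(t)$. So the undetected subspace of $\mathcal N$ is $\tau$-invariant. The isometry $\tau$ is the identity on $\mathcal N_0$, and it rotates the planes $\mathcal N_{jl}$ by distinct angles in $(0,\pi/2)$. It therefore suffices to detect $\mathcal N_0\setminus\R p$ and each plane separately, at every point of the $T$-orbit of $\zeta$.

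\emph{The planes.} Let $U=U'$ have zero diagonal. Then $D(t)p=0$ by (\ref{D}). The geodesic is closed and not constant. So some root $\alpha$, joining two indices in one of the coordinate subspaces of Proposition \ref{closed}(2), has $\alpha(\xi)\geq2\pi/\ell$. Let $E$ be the real block diagonal matrix for which $gEg^{-1}$ is its root vector. Then $[v,E]=sE$, where
$$s=\alpha(\xi)-\alpha(W)-\kappa\alpha(Y)>\pi/\ell_0 .$$
For $Z\in\mathcal N_{jl}$, the $T$-invariance of $U'$ gives
$$\langle\gamma_z(t),E\rangle=e^{it(s/2+\alpha(W)-\alpha(\xi))}\,\tr\big(dU'(E_0^*)\,Z_t\big).$$
One frequency of this function is $-s/2-\kappa\alpha(Y)+|W_j-W_l|$, which lies in $(-s/2,s/2)$. For $Z\neq0$, its coefficient is a nonzero multiple of one entry of the matrix $dU'(E_0^*)$. Since $E$ is not symmetric, we can make that entry nonzero. The same condition then works along the whole $T$-orbit of $\zeta$. There are finitely many such conditions in all, so a generic $U'$ satisfies them.

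\emph{The space $\mathcal N_0$.} Let $U=U''$ be diagonal. Let $J_1,\dots,J_m$ be the blocks with at least two elements. For each $i$, let $e^i$ be a unit normal to the momentum in the factor $S^2$ that belongs to $J_i$. Since $b=\kappa>0$, it is an eigenvector of $a$ with positive eigenvalue.

Its projection $\pr_*e^i$ is a purely imaginary matrix supported on $J_i$. Up to sign, this vector is determined equivariantly by the covector, so $\pr_*\tau_te^i=e^{it\xi}\pr_*e^i$. For $Z=\sum_ls_lp_{J_l}$, the operator $\ad_z\ad_p^{-1}$ multiplies $e^i$ by $s_i$. Put $\mu^l=gp_{J_l}g^{-1}$. Then (\ref{D}) gives
$$\langle\gamma_z(t),e^i\rangle=\sum_l(s_l-s_i)\,\tr\big(dU''(\pr_*e^i)\,\mu^l\big).$$
This is constant in $t$, so $z$ is detected whenever one of these numbers is nonzero.

If $dU''(\pr_*e^i)=\mu^{i+1}$ for $i<m$, the first $m-1$ numbers are $(s_{i+1}-s_i)|\mu^{i+1}|^2$. They vanish simultaneously only for $Z\in\R p$. So a generic $U''$ detects $\mathcal N_0\setminus\R p$ for all the finitely many $T$-orbits.

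Finally take $U=U'+\varepsilon U''$ with small $\varepsilon\neq0$. The planes are still detected, by Lemma \ref{open} and compactness. On $\mathcal N_0$ the term $U'$ contributes nothing.
\end{proof}

\begin{proposition}\label{detect}
There is a map $U$ which detects all null pairs and for which every $V_U$ is finite.
\end{proposition}

\begin{proof}
Start with the map of Lemma \ref{short}. By Lemma \ref{open}, all nearby maps detect the null pairs in a neighbourhood of those on short closed orbits. Cover the remaining compact set by finitely many neighbourhoods as in Lemma \ref{long}. Each of them gives an open and dense condition, so some $U$ detects all null pairs.

Now approximate $U$ in $C^1$ by a polynomial in the entries of the projections onto the lines of the flag. These entries pull back to finite functions on every $N_\cP$.
\end{proof}

\section{Proof of Theorem \ref{main}}

It remains to construct $\chi_1$ and $\chi_2$. The Hilbert transform along the orbits is not smooth where a frequency changes sign. We first modify $h$ so that each frequency stays at zero for a while before it changes sign. The new Hamiltonian need not be strictly convex, but Theorem \ref{second} does not require that.

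\subsection{Thickening the resonances}

Let $\mathfrak b$ be the space of points $q=(\lambda,y)$ with $\sum\lambda_j=0$. Let $\mathcal C=\{|y|<C|\lambda|\}$, with $C$ so large that this cone contains all the values $(\lambda(p),y_\cP(p))$ for $p\neq0$. The word ``symmetric'' refers to permutations of the $\lambda_j$.

\begin{lemma}\label{thick}
Let $\Sigma$ be a finite symmetric set of affine functions on $\mathfrak b$. There are smooth symmetric functions $H'_\cP$ on $\mathcal C$, homogeneous of degree one and arbitrarily $C^1$-close to $H_\cP$, together with maps $\tilde v_\cP:\mathcal C\to\mathfrak b$ and a number $\delta'>0$, with the following properties.
\begin{enumerate}
\item $H'_\cP$ is the restriction of a symmetric convex function which is non-decreasing in $y$.
\item $\tilde v_\cP(q)=\nabla\tilde\psi(r(q)q)$, where $\tilde\psi$ and $r$ are smooth and symmetric and $r$ is homogeneous of degree $-1$.
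\item Near the set $\{H_\cP=h_0\}$, both $H'_\cP$ and $\tilde v_\cP$ are independent of $y$ and of $\cP$, and the last component of $\tilde v_\cP$ is zero.
\item If $\nu\in\Sigma$ and $\nu(\nabla H'_\cP(q))\neq0$, then $\nu(\tilde v_\cP(q))$ has the same sign and has modulus at least $\delta'$.
\end{enumerate}
\end{lemma}

\begin{proof}
We work on a large ball and make the same choices of constants for all $\cP$. Approximate $\frac12h_0^2$ and $\frac12H_\cP^2$ from below, within $\varepsilon$, by symmetric functions $\Psi_0(\lambda)$ and $\Psi_\cP$, each the maximum of finitely many supporting affine functions. Put $\Psi=\max(\Psi_0,\Psi_\cP-2\varepsilon)$. Then $\Psi=\Psi_0$ near $\{H_\cP=h_0\}$.

Let $*$ denote the Legendre transform. For small $\rho>0$ define
$$\Psi'(q)=\Big(\Psi^*+\rho\sum_{\nu\in\Sigma}|\nu|\Big)^*(q)=\min_{|t_\nu|\leq\rho}\Big[\Psi\Big(q-\sum t_\nu\nabla\nu\Big)-\sum t_\nu\,\nu(0)\Big].$$
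This function is polyhedral, convex, symmetric and non-decreasing in $y$. Its value at $q$ depends only on $\Psi$ near $q$.

On each subdifferential of $\Psi'$ the function $\Psi^*+\rho\sum|\nu|$ is affine, and hence so is each $|\nu|$. So no $\nu$ takes both signs there. For a polyhedral function, the subdifferentials at points near $q$ are contained in the one at $q$. Thus there is $\rho'>0$ such that $\nu(\nabla\Psi')$ never takes both signs on a ball of radius $3\rho'$.

Take a radial mollifier which is positive exactly on the open ball of radius $\rho'$. Let $\psi$ be its convolution with $\Psi'$, and $\tilde\psi$ its convolution with $\psi$. Then $\nu(\nabla\tilde\psi)>0$ on the closure of $\{\nu(\nabla\psi)>0\}$, and similarly for the other sign. By compactness, the modulus there is at least some $\delta'>0$.

As $\varepsilon,\rho,\rho'\to0$, the convex function $\psi$ converges to $\frac12H_\cP^2$. The convergence is in $C^1$ on compact subsets of $\overline{\mathcal C}\setminus0$.

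It remains to restore homogeneity. The function $\Xi(q)=\langle q,\nabla\psi\rangle-\psi$ is close to $\frac12H_\cP^2$, and its gradient is $(\mathrm{Hess}\,\psi)q$. Choose a regular value of $\Xi$ near $\frac12$, common to all $\cP$. Since $\mathrm{Hess}\,\psi\geq0$, the radial derivative of $\Xi$ is non-negative everywhere and positive on this level set. So each ray of $\mathcal C$ meets the level set exactly once, transversally, in a point $\hat q=r(q)q$. Put
$$H'_\cP(q)=\langle q,\nabla\psi(\hat q)\rangle,\qquad\tilde v_\cP(q)=\nabla\tilde\psi(\hat q).$$
Because $\Xi$ is constant on the level set, $\nabla H'_\cP(q)=\nabla\psi(\hat q)$. For two points $\hat q,\hat q'$ of the level set, the convexity of $\psi$ gives
$$\langle\hat q',\nabla\psi(\hat q)\rangle\leq\psi(\hat q')+\Xi(\hat q)=H'_\cP(\hat q').$$
So $H'_\cP$ is the supremum of its tangent planes, which gives (1). The other properties follow from the construction.
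\end{proof}

\subsection{The deformation}

Fix $U$ as in Proposition \ref{detect}. On $T^*N_\cP$, let $\mathcal R$ be the representation of $I(N_\cP)$ spanned by the translates of $\theta$. Call a finite function \emph{admissible} if the span of its translates has only irreducible constituents that occur in $\mathcal R\oplus(\mathcal R\otimes\mathcal R)$.

At a covector $\zeta$, choose an eigenbasis of the first component of the momentum, and a top eigenline in each other component. To $w=(w',b)\in\mathfrak b$ associate the transvection whose first component has eigenvalues $w'$ in this basis and whose other components are $b\beta_A\Pi_A$. We denote it by $w$ again. All the resulting abelian subspaces are conjugate. Hence there is a finite symmetric set $\Sigma$ of affine functions, which we take common to all $\cP$ and $\zeta$, such that every admissible function satisfies
\begin{equation}\label{modes}
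f(e^{tW}e^w\zeta)=\sum_{\nu\in\Sigma}f_\nu(\zeta)\,e^{i(t\nu(0)+\nu(w)-\nu(0))}.
\end{equation}

Apply Lemma \ref{thick} to $\Sigma$, and define $h'$ by (\ref{background}) with $H'_\cP$ in place of $H_\cP$. By property (3), $h'$ is a well defined smooth positive Hamiltonian on $T^*M$. By property (1), its lifts to the spaces $N_\cP$ satisfy the assumptions of Section 3.

If the approximation is close enough, $U$ also detects all null pairs of $h'$. Indeed, a limit of undetected null pairs along better and better approximations would be a null pair of $h$. This would contradict Lemma \ref{open}.

By property (2), $\tilde v_\cP$ defines a smooth equivariant field of transvections $\tilde v$, homogeneous of degree zero. Put $\tilde\phi_t\zeta=e^{tW}e^{t\tilde v}\zeta$. This flow commutes with $K_\cP$ and preserves the horizontal covectors. By property (3), the flows for the various $\cP$ descend to a single flow on $T^*M\setminus0$.

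Choose a real Schwartz function $k$ such that $\hat k(\nu)=\int k(t)e^{i\nu t}dt$ equals $i\,\mathrm{sgn}\,\nu$ for $\delta'\leq|\nu|\leq C'$. Here $C'$ bounds all the values $|\nu(\tilde v_\cP)|$. Define
$$\mathsf Kf=\int k(t)\,f\circ\tilde\phi_t\,dt .$$
The derivatives of $\tilde\phi_t$ grow polynomially, so $\mathsf K$ preserves smoothness. It also preserves homogeneity and $K_\cP$-invariance.

Moreover, $\mathsf K$ introduces no new irreducible constituents. Indeed, a finite function is a sum of terms $\langle u,F\rangle$, where $F$ is an equivariant map to a representation and $u$ is an eigenvector of $W$. The operator $\mathsf K$ replaces $F$ by another equivariant map.

Let $f$ be admissible and let $\phi'_t$ be the flow of $h'$. By (\ref{modes}),
$$\mathsf Kf(\phi'_t\zeta)=\sum_\nu f_\nu(\zeta)\,\hat k(\nu(\tilde v_\cP))\,e^{it\nu(\nabla H'_\cP)} .$$
By property (4), $\mathsf Kf+if$ has non-negative spectrum along every orbit of $h'$. Therefore
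$$\chi_1=\mathsf K\theta,\qquad\chi_2=\tfrac12\,\mathsf K\{\chi_1,\theta\}$$
satisfy (\ref{positive}) on every $N_\cP$. They are $K_\cP$-invariant and descend to globally defined Hamiltonians on $T^*M\setminus0$. Let $\Phi_\epsilon$ be the time one map of $\epsilon\chi_1+\epsilon^2\chi_2$ there.

\subsection{Positivity of the flag curvature}

We claim that for all small $\epsilon>0$, the form $Q$ of $h'$ is positive on the non-trivial sections of $\Phi_\epsilon^*\mathcal V$.

Suppose not. Then there are $\epsilon_k\to0$ and non-trivial sections with $Q\leq0$ along the orbits of unit covectors $\zeta_k$. We may assume that $\zeta_k\to\zeta$. Choose a partition $\cP$ available at $\zeta$.

The symplectic manifold $T^*M$ is the quotient by $K_\cP$ of the manifold $\mathcal H$ of horizontal covectors of $N_\cP$. Its vertical distribution is the image of $\mathcal V\cap T\mathcal H$. The flow and the maps $\Phi_\epsilon$ are induced by their lifts, which preserve $\mathcal H$. So our sections lift to sections of $\Phi_{\epsilon_k}^*\mathcal V\cap T\mathcal H$ with the same values of $Q$. For each lift $e$, both $\bar e(0)$ and $\bar e'(0)$ are tangent to $\mathcal H$.

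Subtracting trivial sections changes neither this property nor $Q$. After rescaling, we may thus assume that the lifts are $(Bz^k,z^k)$ with $z^k=z_0^k+tz_1^k$, where $z_0^k,z_1^k$ are orthogonal to the momentum and $|z_0^k|^2+|z_1^k|^2=1$. Pass to a limit $z=z_0+tz_1$. By Theorem \ref{second}, $z_0$ and $z_1$ lie in $\ker a$, and $V_U$ detects neither.

The vectors $(0,z_0)$ and $(-Pz_0,z_1)$ are tangent to $\mathcal H$. If $z_0\neq0$, then $z_0$ is horizontal. If $z_0=0$, then $z_1$ is horizontal and nonzero. In either case we have a horizontal vector in $\ker a$ which is not proportional to the momentum and is not detected. Modulo the momentum, it gives an undetected null pair of $h'$. This contradiction proves the claim.

By Lemma \ref{loewner}, $h'\circ\Phi_\epsilon^{-1}$ is the dual norm of a Finsler metric of positive flag curvature on $G/T$. Theorem \ref{main} is proved.

\end{document}
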